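\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\V}{\mathbb V}
\newcommand{\X}{\mathbb X}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sc}{\mathcal S}
\newcommand{\UU}{\mathcal U}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\vv}{\mathfrak v}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
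\newcommand{\pp}{\mathfrak p}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}

\numberwithin{equation}{subsection}

\begin{document}

\title[Integrality and Galois equivariance of theta lifts]{Integrality and Galois equivariance of theta lifts for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the theta correspondence between two unitary groups is induced, in polynomial weights, by a Betti cohomology class which is algebraic, $p$-integral and Galois equivariant once it is divided by a period. The base is any number field and the signatures are arbitrary. No Shimura variety is needed, and the correspondence is defined on torsion classes. For groups which agree at infinity, we show that it identifies the rational structures on cuspidal cohomology in all degrees at once. The class is constructed in the equivariant cohomology of an indefinite line bundle on a CM abelian variety.
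\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper gives an arithmetic construction of the theta correspondence on the cohomology of unitary groups. The motivation comes from the formulas of Harris (\cite{H97}), Guerberoff (\cite{Gue}) and Guerberoff--Lin (\cite{GL}), which write critical values of standard $L$-functions in terms of periods of holomorphic forms. To use these formulas one has to compare the rational structures that one automorphic representation acquires on different groups, and in \cite{GL} the Tate conjecture is invoked for this purpose. Many of the resulting relations between Petersson norms have since been obtained by comparing $L$-values (see \cite{Chen}, \cite{GHL} and \cite{Jan}). That method yields identities between numbers. The Tate conjecture predicts maps between cohomology groups, and for congruences one needs these maps to be integral.

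The theta correspondence is the natural source of such maps. Harris studied its rationality in coherent cohomology (\cite{H99}), and Prasanna proved an integrality theorem for the Shimizu lift (\cite{Pra}). Ichino and Prasanna used theta series to realize the Jacquet--Langlands correspondence by Hodge classes (\cite{IP}). These works, like the lift of Kudla and Millson (\cite{KM}), involve a Shimura variety on at least one side. The construction below works directly in Betti cohomology, over any number field and with integral coefficients.

We need some notation. Let $F/F^+$ be a CM extension with a CM type $\Phi$. Let $K$ be a finite extension of $F^+$ which does not contain $F$, and put $K'=KF$. Every number field $K$ occurs, since $F$ may be imaginary quadratic. Let $V$ and $W$ be hermitian spaces for $K'/K$, with unitary groups $G$ and $G'$ and locally symmetric manifolds $Y_V$ and $Y_W$ of neat level. A family $\lambda$ of partitions, indexed by the embeddings of $K'$ above $\Phi$, defines a local system $M_\lambda$ on each of the two manifolds. A purely imaginary element $\delta\in F^\times$ gives a Weil representation of $G(\A)\times G'(\A)$ on a Schwartz space $S(\X(\A))$. To each $\varphi\in S(\X(\A_f))$ invariant under the levels we attach a closed differential form on $Y_V\times Y_W$, given by a theta series (Subsection \ref{ss:forms}). Integration against this form is a map
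\[
\Theta_\varphi:H^i_c(Y_V,M_{\lambda,\C})\longrightarrow H^{i+e}(Y_W,M_{\lambda,\C}),
\]
where the integer $e$ depends only on the archimedean data. Our main result is the following.

\begin{thm1}
There is a period $\Omega_\lambda\in\C^\times$ with the following properties. Put $\Sc_\lambda=\Omega_\lambda^{-1}S(\X(\A_f),\Qb)$.
\begin{enumerate}
\item If $\varphi\in\Sc_\lambda$, then $\Theta_\varphi$ is defined over $\Qb$.
\item Let $\sigma\in\Gal(\Qb/\Q)$. There is a $\sigma$-linear, $G(\A_f)\times G'(\A_f)$-equivariant bijection $\varphi\mapsto{}^\sigma\varphi$ from $\Sc_\lambda$ to the space $\Sc_{{}^\sigma\lambda}$ of a Weil representation attached to the CM type $\sigma\Phi$, such that
\[
\sigma\circ\Theta_\varphi=\Theta_{{}^\sigma\varphi}\circ\sigma.
\]
\item Let $\OO$ be a valuation ring of $\Qb$ of residue characteristic $p$. Fix the levels at $p$, stable lattices $M_{\lambda,\OO}$, and an invariant $\varphi_p\in S(\X(\Q_p),\Qb)$. There is a constant $d\in\Qb^\times$, depending only on these data, for which the following holds. For all levels away from $p$, every invariant $\varphi^p\in S(\X(\A_f^p),\OO)$ and every $\OO$-module $N$, there is a map
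\[
\Theta_{\varphi^p,N}:H^i_c(Y_V,M_{\lambda,\OO}\otimes N)\longrightarrow H^{i+e}(Y_W,M_{\lambda,\OO}\otimes N).
\]
It is linear in $\varphi^p$, functorial in $N$, and compatible with the Hecke operators away from $p$. For $N=\C$ it is $\Theta_\varphi$ with $\varphi=d\,\Omega_\lambda^{-1}\varphi_p\otimes\varphi^p$.
\end{enumerate}
\end{thm1}

There is no condition on $p$, on the ramification, or on the regularity of $\lambda$. In particular, trivial coefficients are allowed. The period $\Omega_\lambda$ compares algebraic and analytic bases on a CM abelian variety (Subsection \ref{ss:periods}).

The idea of the proof is as follows. The space $\V=\Hom_{K'}(V,W)$ becomes a complex vector space over $\R$ by means of $\Phi$. Its quotient by a lattice is a CM abelian variety $B$, on which an arithmetic subgroup $\Gamma$ of $G\times G'$ acts. The hermitian form defines a $\Gamma$-equivariant line bundle $\LL$ on $B$. This bundle is usually not ample, and its cohomology lies in a single degree $b$. Restriction to the origin therefore gives a map
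\[
H^b(B,\LL)^\Gamma=H^b_\Gamma(B,\LL)\longrightarrow H^b(\Gamma,\LL|_0).
\]
The map is algebraic, and it is integral because $B$ has good reduction. A computation in the Dolbeault complex shows that its values are the classes of theta series.

As an application, we consider groups which agree at infinity. For a cuspidal representation $\pi$ of $G(\A)$, write
\[
H(\pi)=H^*(\g,K_\infty;\pi_\infty\otimes M_\lambda)\otimes\pi_f
\]
for its contribution to cohomology. Every cohomological $\pi$ has a twist with coefficients of the form $M_\lambda$.

\begin{thm2}
Suppose that $V\otimes_\Q\R\cong W\otimes_\Q\R$ and that $i\tau(\delta)>0$ for all $\tau\in\Phi$. Let $\pi$ be cuspidal with $H(\pi)\neq0$, and suppose that its theta lift $\pi'$ is non-zero and cuspidal. Then $e=0$ and $\pi'_\infty\cong\pi_\infty$. Moreover, there is a surjection $t_f:S(\X(\A_f))\otimes\pi_f\to\pi'_f$ such that on $H(\pi)$ we have
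\[
\Theta_\varphi(\alpha\otimes x)=\pm\,\alpha\otimes t_f(\varphi\otimes x),
\]
up to a rational factor depending only on the level. The sign depends only on the degree of $\alpha$.
\end{thm2}

When $K$ has a complex place, $H(\pi)$ is spread over several degrees. Theorems 1 and 2 then show that $\pi$ and $\pi'$ define the same rational structure in all these degrees, up to one common scalar (Corollary \ref{cor:structures}). We also deduce an algebraicity statement for central $L$-values (Corollary \ref{cor:values}).

These results leave two questions open. We do not prove that the motives attached to different signatures are exterior powers of one another, which is the full prediction of the Tate conjecture in \cite{GL}. We also do not prove that the lift of a given torsion class is non-zero. Part (3) of Theorem 1 thus supplies the maps for a torsion correspondence in the sense of \cite{CV}, but not their injectivity.

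Several ingredients are borrowed. The use of equivariant coherent cohomology of CM abelian varieties is due to Kings and Sprang (\cite{KS}), who apply it to the Poincar\'e bundle and obtain Eisenstein classes. Cohomological lifts for general linear groups appear in \cite{BCG}. On the large unitary group, our differential forms are the holomorphic forms of Kazhdan, Borel--Wallach and Anderson (\cite{Kaz}, \cite{BW}, \cite{And}), in the shape given to them in \cite{KM} and \cite{BMM}. The description of the Dolbeault complex by the Heisenberg group goes back to Cartier (\cite{Car}). Polishchuk related line bundles of index one to indefinite theta series (\cite{Pol}).

\subsection*{Notation and conventions}
We let $\Qb$ be the algebraic closure of $\Q$ in $\C$, and $\A$ the ring of ad\`eles of $\Q$. All groups are regarded over $\Q$ by restriction of scalars. Hermitian forms are non-degenerate and linear in the first variable. Lie algebras are complexified. For a subring $R$ of $\C$, we write $S(\,\cdot\,,R)$ for the locally constant, compactly supported functions with values in $R$.

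\section{Automorphic representations and theta series}

\subsection{Unitary groups and local systems}\label{ss:groups}
Let $P=G\times G'$. The real points of $G$ and $G'$ are products of groups $U(r,s)$ and $\GL_n(\C)$, so they are connected. Fix maximal compact subgroups $K_\infty$ and $K'_\infty$, with Cartan decompositions $\g=\kk\oplus\pp$ and $\g'=\kk'\oplus\pp'$. For a product $\UU\subset P(\A_f)$ of two neat compact open subgroups, we have
\[
Y_V\times Y_W=P(\Q)\backslash P(\A)/(K_\infty\times K'_\infty)\UU.
\]
Both factors are oriented manifolds.

The group $P$ acts on $\V=\Hom_{K'}(V,W)$ by $x\mapsto g'xg^{-1}$. It preserves the skew-hermitian form $\delta\Tr_{K'/F}\tr(xy^*)$ over $F$, where $y^*$ is the adjoint of $y$. Let $E$ be the trace of this form from $F$ to $\Q$; it is a symplectic form on $\V$. The isomorphism $F\otimes\R\cong\C^\Phi$ makes $\vv=\V\otimes_\Q\R$ a complex vector space, with the hermitian form
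\[
H(z,w)=\pi\bigl(E(iz,w)+iE(z,w)\bigr).
\]
Let $(a,b)$ be the signature of $H$. The Cartan involutions determine an orthogonal decomposition $\vv=\vv_+\oplus\vv_-$ into a positive and a negative subspace. These are preserved by $K_\infty\times K'_\infty$ and exchanged by $\pp\oplus\pp'$. We fix an adapted orthogonal basis $e_1,\dots,e_{a+b}$ with $H(e_j,e_j)=\epsilon_j=\pm1$, the last $b$ vectors being negative.

Let $\Phi'$ be the set of embeddings $\tau:K'\to\Qb$ above $\Phi$, and let $V_\tau=V\otimes_{K',\tau}\Qb$. Then $\vv$ has the $\Qb$-form $\bigoplus_{\tau\in\Phi'}\Hom(V_\tau,W_\tau)$. Let $\lambda=(\lambda_\tau)_{\tau\in\Phi'}$ be a family of partitions with at most $\min(\dim V,\dim W)$ parts, and let $k=\sum|\lambda_\tau|$. Using Schur functors, put
\[
S_\lambda(V)=\bigotimes_{\tau\in\Phi'}S_{\lambda_\tau}(V_\tau),\qquad M_\lambda(V)=S_\lambda(V)^*,
\]
and similarly for $W$. These define the local systems $M_\lambda$. The Cauchy decomposition gives a projection
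\begin{equation}\label{eq:cauchy}
\Sym^k\vv^*\longrightarrow\Hom(M_\lambda(V),M_\lambda(W))_\C,
\end{equation}
defined by universal formulas with rational coefficients. For $\sigma\in\Gal(\Qb/\Q)$ we define ${}^\sigma\lambda$ by $({}^\sigma\lambda)_{\sigma\tau}=\lambda_\tau$. There is a natural $\sigma$-linear isomorphism $M_\lambda\to M_{{}^\sigma\lambda}$. The induced map on cohomology is the one denoted by $\sigma$ in Theorem 1.

\subsection{The Weil representation}
Let $\psi$ be the character of $\A/\Q$ with $\psi_\infty(t)=e^{2\pi it}$, and let $\X$ be a Lagrangian $\Q$-subspace of $(\V,E)$. The Schr\"odinger representation consists of operators $\rho(x)$ on $S(\X(\A))$, for $x\in\V\otimes\A$, with
\[
\rho(x)\rho(y)=\psi(E(x,y)/2)\rho(x+y).
\]
The distribution $\theta(\phi)=\sum_{x\in\X}\phi(x)$ is invariant under $\rho(\V)$.

For $w\in\vv$, write $d\rho(w)=\nabla_w+\overline\nabla_w$, where $\nabla_w$ is linear and $\overline\nabla_w$ is antilinear in $w$. The only non-zero commutators are $[\nabla_w,\overline\nabla_{w'}]=H(w,w')$. Putting $D_j=\epsilon_j\overline\nabla_{e_j}$, we get $[\nabla_{e_i},D_j]=\delta_{ij}$. Fix a Gaussian $v_0\in S(\X(\R))$ which is killed by $D_j$ for $j\leq a$ and by $\nabla_{e_j}$ for $j>a$.

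\begin{dfn}
A \emph{normalized Weil representation} is a smooth representation $\omega=\omega_\infty\otimes\omega_f$ of $P(\A)$ on $S(\X(\A))$ such that $\omega(g)\rho(x)\omega(g)^{-1}=\rho(gx)$, the distribution $\theta$ is invariant under $P(\Q)$, and
\begin{equation}\label{eq:normalized}
d\omega(X)=-\sum_j\nabla_{Xe_j}D_j\qquad(X\in\g\oplus\g').
\end{equation}
\end{dfn}

Such a representation exists, and even extends to the unitary group of $\V$ over $F$. Indeed, the metaplectic cover splits over that group compatibly with rational points (\cite{GR}, \cite{Kud}), which gives the first two conditions. The two sides of (\ref{eq:normalized}) have the same commutators with $d\rho$, so they differ by a character of the Lie algebra. On the maximal compact subalgebra, the right side acts on $v_0$ by $-\tr(X|\vv_-)$, so this character is integral. We remove it by twisting with an automorphic character of $U(1)$ composed with the determinant.

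Two normalized Weil representations differ by a character of $P(\Q)\backslash P(\A_f)$, which has finite order. We fix one of them.

\subsection{The theta forms}\label{ss:forms}
Consider the complex of $P(\R)$-modules
\[
\KK^q=\omega_\infty\otimes\textstyle\bigwedge^q\vv,\qquad\bar\partial=\sum_jD_j\otimes(e_j\wedge\,\cdot\,).
\]
Let $\iota_j$ be the contraction with the $j$-th vector of the dual basis, and put
\[
\xi_0=v_0\otimes e_{a+1}\wedge\dots\wedge e_{a+b},\qquad h(X)=-\sum_j\nabla_{Xe_j}\otimes\iota_j.
\]
For $X_1,\dots,X_q\in\pp\oplus\pp'$, define $c_q(X_1,\dots,X_q)=h(X_1)\cdots h(X_q)\xi_0\in\KK^{b-q}$.

\begin{lemma}\label{lem:cocycle}
Each $c_q$ is a relative Lie algebra cochain. We have $\bar\partial c_0=0$, $\bar\partial c_q=dc_{q-1}$ for $1\leq q\leq b$, and $dc_b=0$.
\end{lemma}

\begin{proof}
The operators $h(X)$ anticommute with one another. The commutation relations give
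\[
\bar\partial h(X)+h(X)\bar\partial=-\sum_j\nabla_{Xe_j}D_j+\sum_j(Xe_j)\wedge\iota_j.
\]
By (\ref{eq:normalized}), the right side is the action of $X$ on $\KK^\bullet$. Also $[X,h(Y)]=h([X,Y])$. The definition of $v_0$ shows that $\bar\partial\xi_0=0$, and that $h(Y)\xi_0=0$ for $Y\in\kk\oplus\kk'$. Hence $\xi_0$ is invariant under $K_\infty\times K'_\infty$, and $c_q$ is alternating and equivariant.

Moving $\bar\partial$ to the right, we find
\[
\bar\partial c_q(X_1,\dots,X_q)=\sum_i(-1)^{i-1}h(X_1)\cdots h(X_{i-1})\,X_i\,h(X_{i+1})\cdots h(X_q)\xi_0.
\]
Now move $X_i$ to the left. Each commutator contributes a factor $h([X_i,X_l])$ with $[X_i,X_l]\in\kk\oplus\kk'$. This factor anticommutes with the others and kills $\xi_0$. What remains is $dc_{q-1}$. The case $q=b+1$ gives $dc_b=0$.
\end{proof}

Explicitly,
\begin{equation}\label{eq:det}
c_b(X_1,\dots,X_b)=\pm\det\bigl(\nabla_{X_ie_{a+j}}\bigr)_{1\leq i,j\leq b}\,v_0.
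\end{equation}
Sending $\phi$ to the polynomial $z\mapsto\nabla_z^k\phi/k!$ is an equivariant map $\omega_\infty\to\omega_\infty\otimes\Sym^k\vv^*$. Let $\kappa_k$ be the image of $c_b$ under this map, and let $\kappa_\lambda$ be its projection under (\ref{eq:cauchy}).

For $\varphi\in\omega_f^{\UU}$, the function $g\mapsto\theta(\omega(g)(\kappa_\lambda\otimes\varphi))$ defines a closed $b$-form $\theta_\lambda(\varphi)$ on $Y_V\times Y_W$, with values in $\Hom(M_\lambda(V),M_\lambda(W))_\C$. We put $e=b-\dim Y_V$ and
\begin{equation}\label{eq:Theta}
\Theta_\varphi(\alpha)=\int_{Y_V}\alpha\wedge\theta_\lambda(\varphi).
\end{equation}
This is a cup product followed by integration along an oriented fibre. It therefore makes sense with any coefficients in which the class of $\theta_\lambda(\varphi)$ is defined.

\section{The algebraic construction, conjugation and the main theorem}

\subsection{A tower of CM abelian varieties}\label{ss:tower}
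Call a $\Z$-lattice $\Lambda\subset\V$ \emph{even} if $E(\Lambda,\Lambda)\subset2\Z$. For such a lattice, let $B_\Lambda=\vv/\Lambda$. Let $\LL$ be the line bundle on $B_\Lambda$ whose sections are the functions satisfying
\begin{equation}\label{eq:automorphy}
f(z+x)=e^{H(z,x)+H(x,x)/2}f(z)\qquad(x\in\Lambda).
\end{equation}
It is symmetric, and it is rigidified by evaluation at $0$. These bundles are compatible with the isogenies $B_{\Lambda'}\to B_\Lambda$ for $\Lambda'\subset\Lambda$, and with the isomorphisms $\gamma:B_\Lambda\to B_{\gamma\Lambda}$ for $\gamma\in P(\Q)$.

We use Mumford's index theorem (\cite{Mum}, \S16). It states that a non-degenerate line bundle on an abelian variety has cohomology in exactly one degree. For $\LL$ this degree is $b$, and the dimension is the absolute value of the Pfaffian of $E$ on $\Lambda$.

\begin{lemma}\label{lem:models}
Let $R$ be $\Qb$ or $\OO$. The pair $(B_\Lambda,\LL)$ has a unique model consisting of an abelian scheme over $R$ and a rigidified line bundle. All the compatibilities above are defined over $R$. The module $H^q(B_\Lambda,\LL)$ is zero for $q\neq b$ and is finite free for $q=b$.
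\end{lemma}

\begin{proof}
The torus $B_\Lambda$ is isogenous to a power of an abelian variety of CM type $(F,\Phi)$. It therefore descends uniquely to $\Qb$, together with all homomorphisms, and it has good reduction (\cite{ST}). The N\'eron--Severi group is the same over $\Qb$ and over $\C$. The symmetric bundles in a given class form a torsor under the $2$-torsion of the dual variety, so $\LL$ descends to $\Qb$.

A rigidified bundle has no automorphisms, and it extends uniquely to the abelian scheme over the local ring of a number field. Homomorphisms extend by the N\'eron property. This proves the first two assertions.

By semicontinuity, $H^b$ is non-zero on the special fibre. The index theorem then shows that both fibres have cohomology only in degree $b$. The last assertion follows from cohomology and base change.
\end{proof}

We next recall the analytic description of these spaces. Let $\omega_f^\Lambda$ be the finite-dimensional space of vectors fixed by $\rho(\Lambda\otimes\widehat\Z)$. For $\phi\in\omega_\infty\otimes\omega_f^\Lambda$, put
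\[
f_\phi(z)=e^{H(z,z)/2}\,\theta(\rho(z)\phi)\qquad(z\in\vv).
\]
This function satisfies (\ref{eq:automorphy}). By Fourier expansion, $\phi\mapsto f_\phi$ is an isomorphism onto the space of smooth sections of $\LL$ (see \cite{Car} and \cite{Mum3}). The invariance of $\theta$ gives $f_{\omega(\gamma)\phi}(z)=f_\phi(\gamma^{-1}z)$ for $\gamma\in P(\Q)$. Differentiating the relation $\rho(z)\rho(w)=e^{i\operatorname{Im}H(z,w)}\rho(z+w)$, we get
\begin{equation}\label{eq:derivatives}
f_{\overline\nabla_w\phi}=\bar\partial_wf_\phi,\qquad f_{\nabla_w\phi}=\partial_wf_\phi-H(w,z)f_\phi.
\end{equation}

Identify $w\in\vv$ with the $(0,1)$-form $H(w,dz)$. By the first formula, the Dolbeault complex of $\LL$ is then $\KK^\bullet\otimes\omega_f^\Lambda$. The forms $\xi_0\otimes\varphi$ are harmonic, since the adjoint of $\overline\nabla_w$ is $-\nabla_w$. Comparing dimensions, we obtain an isomorphism
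\begin{equation}\label{eq:identification}
\omega_f^\Lambda\cong H^b(B_\Lambda,\LL)_\C,\qquad\varphi\mapsto[\xi_0\otimes\varphi].
\end{equation}
By the proof of Lemma \ref{lem:cocycle}, the connected group $P(\R)$ acts trivially on the cohomology of $\KK^\bullet$. Hence (\ref{eq:identification}) is compatible with the action of $P(\Q)$ as $\Lambda$ varies.

\subsection{Lattices and CM periods}\label{ss:periods}
We treat the rational and the integral case together.
\begin{itemize}
\item For $R=\Qb$, let $I$ be the set of all even lattices. Put $\Delta=P(\Q)$ and $P^\flat=P(\A_f)$.
\item For $R=\OO$, fix a compact open subgroup $\UU_p\subset P(\Q_p)$ and a $\UU_p$-stable lattice $\Lambda_p\subset\V\otimes\Q_p$ with $E(\Lambda_p,\Lambda_p)\subset2\Z_p$. Let $I$ be the set of even lattices with completion $\Lambda_p$ at $p$. Put $\Delta=P(\Q)\cap\UU_p$ and $P^\flat=P(\A_f^p)$.
\end{itemize}
In both cases the transition maps of the tower $(B_\Lambda)_{\Lambda\in I}$ are \'etale over $R$, and $\Delta$ acts on the tower. Define
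\[
\Sc_R=\varinjlim_{\Lambda\in I}H^b(B_\Lambda,\LL).
\]
By (\ref{eq:identification}), this is a $\Delta$-stable $R$-submodule of $\omega_f$.

\begin{lemma}\label{lem:lattice}
There are a number $\Omega_\theta\in\C^\times$ and an $\OO$-lattice $\Sc_p$ in the finite-dimensional space $\omega_p^{\Lambda_p}$ such that
\[
\Sc_{\Qb}=\Omega_\theta^{-1}S(\X(\A_f),\Qb),\qquad\Sc_\OO=\Sc_p\otimes_\OO S(\X(\A_f^p),\OO).
\]
Moreover, $\Sc_R$ is stable under $\omega(P^\flat)$.
\end{lemma}

\begin{proof}
We give the proof for $R=\OO$. For $R=\Qb$ one omits the factor at $p$.

Let $x\in\V\cap\Lambda_p$, and let $\Lambda\in I$ be so small that $E(x,\Lambda)\subset\Z$. The operator $\rho_f(x)$ is induced by an automorphism of finite order of $\LL$, which covers the translation by the torsion point $-x$. That translation also lifts to an automorphism of $\LL$ over $\OO$, a power of which is a unit scalar. The two lifts differ by a constant with a power in $\OO^\times$, and hence by a unit. It follows that $\Sc_\OO$ is stable under $\rho(\V\otimes\A_f^p)$.

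Let $X'\subset X$ be compact open subgroups of $\X(\A_f^p)$. Their index is prime to $p$. So the translations and the multiplications by characters generate the full algebra of $\OO$-linear endomorphisms of $S(X/X',\OO)$. This forces the stated tensor decomposition. The $\Lambda$-invariants of $\Sc_\OO$ are $H^b(B_\Lambda,\LL)$, because the transition maps are Galois coverings of degree prime to $p$. Therefore $\Sc_p$ is a lattice.

For $g\in P^\flat$, the operator $\omega(g)$ normalizes the operators $\rho(x)$. By the same argument, it multiplies $S(\X(\A_f^p),\OO)$ by a scalar. This defines a homomorphism $c:P^\flat\to\C^\times/\OO^\times$. It is trivial on the stabilizer of any non-zero vector, which is open. The group $\C^\times/\OO^\times$ is torsion-free. Since $\Delta$ preserves $\Sc_\OO$ and acts on $\omega_p^{\Lambda_p}$ through a finite group, $c$ is also trivial on $\Delta$. By the finiteness of class numbers, $c$ has finite image, so it is trivial.
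\end{proof}

Let $J_{k,R}$ be the module of $k$-jets of sections of $\LL$ along the zero section. It does not depend on $\Lambda\in I$. It is finite free over $R$ and carries an action of $\Delta$. Taylor expansion of the functions (\ref{eq:automorphy}) identifies $J_{k,R}\otimes\C$ with $\bigoplus_{j\leq k}\Sym^j\vv^*$.

For $\tau\in\Phi$, the $\tau$-eigenspace in the cotangent space of $B_\Lambda$ over $\Qb$ is an irreducible module over $\End_F(\V)\otimes_{F,\tau}\Qb$. It is therefore equal to $\Omega_\tau(\V\otimes_{F,\tau}\Qb)^*$ for some $\Omega_\tau\in\C^\times$. These numbers are the usual CM periods of $(F,\Phi)$.

The norm one group $F^1$ acts on the multihomogeneous parts of $J_{k,\Qb}\otimes\C$ by distinct characters. So the grading is defined over $\Qb$, and $J_{k,\Qb}$ is the sum of the symmetric powers of the algebraic cotangent space up to degree $k$. Consequently the projection (\ref{eq:cauchy}), divided by $\prod_{\tau\in\Phi'}\Omega_{\tau|F}^{|\lambda_\tau|}$, gives a map
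\begin{equation}\label{eq:pr}
\operatorname{pr}_\lambda:J_{k,\Qb}\longrightarrow\Hom(M_\lambda(V),M_\lambda(W)).
\end{equation}
We define
\[
\Omega_\lambda=\Omega_\theta\prod_{\tau\in\Phi'}\Omega_{\tau|F}^{|\lambda_\tau|}.
\]

\subsection{Restriction to the origin}
The group $\Delta$ acts on the scheme $\widetilde B=\varprojlim_{\Lambda\in I}B_\Lambda$ and on $\LL$. Using the Godement resolution, we regard $R\Gamma(\widetilde B,\LL)$ as a complex of $R[\Delta]$-modules. By Lemma \ref{lem:models}, its only cohomology group is $\Sc_R$, in degree $b$. Taking jets at the origin gives a morphism
\[
\operatorname{ev}:\Sc_R\cong R\Gamma(\widetilde B,\LL)[b]\longrightarrow J_{k,R}[b]
\]
in the derived category of $R[\Delta]$-modules.

Let $\UU$ be a level. If $R=\OO$, assume that $\UU=\UU_p\UU^\flat$ with $\UU^\flat\subset P^\flat$. If $R=\Qb$, put $\UU^\flat=\UU$. Let $\mathcal D$ be the symmetric space of $P(\R)$. By weak approximation, $Y_V\times Y_W=\Delta\backslash(\mathcal D\times P^\flat/\UU^\flat)$. The action is free and $\mathcal D$ is contractible, so
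\begin{equation}\label{eq:ext}
H^b(Y_V\times Y_W,J_{k,R})=\Ext^b_{R[\Delta]}\bigl(R[P^\flat/\UU^\flat],J_{k,R}\bigr).
\end{equation}

Let $\varphi\in\Sc_R^{\UU}$. By Lemma \ref{lem:lattice}, the rule $g\mapsto\omega(g)\varphi$ defines a $\Delta$-linear map $R[P^\flat/\UU^\flat]\to\Sc_R$. Composing it with $\operatorname{ev}$, we obtain a class
\[
\vartheta_k(\varphi)\in H^b(Y_V\times Y_W,J_{k,R}).
\]
This class is linear in $\varphi$, and its formation is compatible with the inclusion $\OO\subset\Qb$. A Hecke operator $T$ for $(P^\flat,\UU^\flat)$ acts on (\ref{eq:ext}) through an endomorphism of $R[P^\flat/\UU^\flat]$. Therefore
\begin{equation}\label{eq:hecke}
T\vartheta_k(\varphi)=\vartheta_k(\omega(T)\varphi).
\end{equation}
This identity holds in cohomology over $R$, torsion included.

\begin{prop}\label{prop:comparison}
Over $\C$, the component of $\vartheta_k(\varphi)$ with values in $\Sym^k\vv^*$ is represented by the form $\pm\,\theta(\omega(\cdot)(\kappa_k\otimes\varphi))$. The sign depends only on $b$.
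\end{prop}

\begin{proof}
It suffices to treat one connected component $\Gamma\backslash\mathcal D$. After translating $\varphi$, we may assume that $\Gamma$ fixes $\varphi$. Choose a $\Gamma$-stable $\Lambda\in I$ with $\varphi\in H^b(B_\Lambda,\LL)$. By construction, the restriction of $\vartheta_k(\varphi)$ to this component is the image of $\varphi$ under
\[
H^b(B_\Lambda,\LL)^\Gamma=H^b\bigl(\Gamma,R\Gamma(B_\Lambda,\LL)\bigr)\longrightarrow H^b(\Gamma,J_{k,R}).
\]

Over $\C$, we may compute this map with analytic sheaves by GAGA. The map which takes a holomorphic section to its $k$-jet at $0$ extends equivariantly to the Dolbeault resolution. Namely, a smooth section is sent to the holomorphic part of its Taylor polynomial, and forms of positive degree are sent to zero. The function $H(w,z)$ is antiholomorphic in $z$ and vanishes at $0$. So by (\ref{eq:derivatives}), the term of degree $k$ attached to $f_\phi$ is
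\begin{equation}\label{eq:jet}
z\longmapsto\theta(\nabla_z^k\phi)/k!.
\end{equation}

The hypercohomology of $\Gamma$ with values in the Dolbeault complex is computed by the double complex of $\Gamma$-invariant forms on $\mathcal D$ with values in $\KK^\bullet\otimes\omega_f^\Lambda$. By Lemma \ref{lem:cocycle}, the sum $\sum_q\pm\,c_q\otimes\varphi$, with suitable universal signs, is a cocycle of total degree $b$. Its component of degree $0$ on $\mathcal D$ takes the value $\xi_0\otimes\varphi$ at the base point. By (\ref{eq:identification}), this cocycle therefore represents $\varphi$.

The jet map kills every component except $\pm\,c_b\otimes\varphi$. By (\ref{eq:jet}), it sends that component to the stated form.
\end{proof}

\subsection{Conjugation}
Let $\sigma\in\Gal(\Qb/\Q)$, and take $R=\Qb$. A prime will denote objects attached to the conjugate data.

\begin{lemma}\label{lem:conjugation}
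There is $c\in(F^+)^\times$ such that the conjugate by $\sigma$ of the tower $(B_\Lambda,\LL)$ is $P(\Q)$-equivariantly isomorphic to the tower attached to $(c\delta,\sigma\Phi)$. The resulting $\sigma$-linear bijection $\Sc_{\Qb}\to\Sc'_{\Qb}$ is $P(\A_f)$-equivariant, for a suitable normalized Weil representation $\omega'$.
\end{lemma}

\begin{proof}
The algebra $\End_F(\V)$ acts on ${}^\sigma B_\Lambda$ up to isogeny. Counting dimensions, we see that $H_1({}^\sigma B_\Lambda(\C),\Q)$ is isomorphic to $\V$ as a module over this algebra. Fix such an isomorphism. The action of $F$ on the Lie algebra shows that the new complex structure is given by $\sigma\Phi$.

The Chern class of ${}^\sigma\LL$ is a symplectic form on $\V$ which is invariant under the unitary group of $\V$ over $F$. It is therefore the form attached to $c\delta$ for some $c\in(F^+)^\times$. The bundle ${}^\sigma\LL$ is symmetric, so on small lattices it is the bundle (\ref{eq:automorphy}) for the new data. The rigidifications make these isomorphisms unique, and hence equivariant. This proves the first assertion.

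On torsion points, $\sigma$ induces an automorphism $s$ of $\V\otimes\A_f$ which commutes with $\End_F(\V)$, and hence with $P(\A_f)$. As in the proof of Lemma \ref{lem:lattice}, the operators $\rho(x)$ come from lifts of translations. So $\sigma\rho(x)\sigma^{-1}=\zeta(x)\rho'(sx)$ for some scalars $\zeta(x)$. We have $\zeta(nx)=\zeta(x)^n$ for $n\in\Z$. Equivariance under $-1$ gives $\zeta(-x)=\zeta(x)$. Thus $\zeta(x)=\zeta(x/2)^2=1$.

It follows that $\sigma\omega_f\sigma^{-1}$ differs from the finite part of any normalized Weil representation by a smooth character of $P(\A_f)$. This character is trivial on $P(\Q)$ by the first assertion. We absorb it into $\omega'$.
\end{proof}

\subsection{The main theorem}
We can now assemble the results of this section. For a Hecke operator $T$, we denote its transpose by $T^t$.

\begin{thm}\label{thm:main}
Theorem 1 holds with the period $\Omega_\lambda$ of Subsection \ref{ss:periods}. The compatibility in part (3) is the identity
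\[
\Theta_{\omega(T\otimes T')\varphi^p,N}=T'\circ\Theta_{\varphi^p,N}\circ T^t,
\]
for Hecke operators $T$ of $G(\A_f^p)$ and $T'$ of $G'(\A_f^p)$ with coefficients in $\OO$.
\end{thm}

\begin{proof}
Let $\varphi_0\in S(\X(\A_f),\Qb)^{\UU}$. By Lemma \ref{lem:lattice} and Proposition \ref{prop:comparison},
\begin{equation}\label{eq:main}
\bigl[\theta_\lambda(\Omega_\lambda^{-1}\varphi_0)\bigr]=\pm\operatorname{pr}_\lambda\vartheta_k(\Omega_\theta^{-1}\varphi_0).
\end{equation}
The right side has coefficients in $\Qb$. In view of (\ref{eq:Theta}), this proves (1).

Every step in the construction of the right side commutes with base change by $\sigma$. This is clear for $\operatorname{ev}$ and for the grading of $J_{k,\Qb}$ by $F^1$. For the map $g\mapsto\omega(g)\varphi$ it follows from Lemma \ref{lem:conjugation}. The number $\Omega_\tau$ amounts to an algebraic isomorphism of $(\V\otimes_{F,\tau}\Qb)^*$ with the $\tau$-part of the cotangent space. We use the conjugate of this isomorphism to choose $\Omega'_{\sigma\tau}$, and then $\operatorname{pr}_\lambda$ is carried to $\operatorname{pr}_{{}^\sigma\lambda}$. The bijection of Lemma \ref{lem:conjugation}, rescaled by these periods, is a bijection $\Sc_\lambda\to\Sc_{{}^\sigma\lambda}$ which satisfies (2).

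For (3), choose a $\UU_p$-stable lattice $\Lambda_p$ so small that it is even and fixes $\varphi_p$. Choose $d_1,d_2\in\Qb^\times$ such that
\[
d_1\Omega_\theta^{-1}\varphi_p\in\Sc_p,\qquad d_2\operatorname{pr}_\lambda(J_{k,\OO})\subset\Hom_\OO\bigl(M_{\lambda,\OO}(V),M_{\lambda,\OO}(W)\bigr).
\]
Neither condition involves the level away from $p$. By Lemma \ref{lem:lattice}, the class
\[
\pm\,d_2\operatorname{pr}_\lambda\vartheta_k\bigl(d_1\Omega_\theta^{-1}\varphi_p\otimes\varphi^p\bigr)
\]
is defined over $\OO$ for every invariant $\OO$-valued $\varphi^p$. We define $\Theta_{\varphi^p,N}$ as the cup product with this class followed by integration over $Y_V$. Linearity and functoriality are clear. The Hecke identity follows from (\ref{eq:hecke}) and the projection formula. The assertion for $N=\C$ follows from (\ref{eq:main}), with $d=d_1d_2$.
\end{proof}

\begin{rem}
Suppose that $\lambda=0$, that $p$ is odd, and that $\varphi_p\neq0$ is fixed by a self-dual $\UU_p$-stable lattice $\Lambda_p$. Then $J_{0,\OO}=\OO$ and $\Sc_p$ has rank one. Choosing a generator of $\Sc_p$ normalizes the integral lift canonically, up to a unit of $\OO$.
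\end{rem}

\begin{rem}
If $\omega(T')\varphi^p=\omega(T^t)\varphi^p$, then $T'\Theta_{\varphi^p,N}=\Theta_{\varphi^p,N}T$. Relations of this kind, for spherical vectors, express the unramified theta correspondence. They are identities between Schwartz functions, so they also govern the Hecke eigenvalues of lifts of torsion classes.
\end{rem}

\section{Applications to groups which agree at infinity}

\subsection{The archimedean kernel}\label{ss:kernel}
From now on we assume the hypotheses of Theorem 2, and we fix an isometry $V\otimes\R\cong W\otimes\R$. We identify $G'(\R)$ with $G(\R)$, and take $K'_\infty=K_\infty$. Then $\vv$ is the complex algebra $\End_{K'}(V)\otimes\R$, which is also the complexified Lie algebra $\g$.

By the condition on $\delta$, we have $H(x,y)=\mathbf t(xy^*)$, where $\mathbf t$ is a combination with positive coefficients of the traces of the simple factors of $\vv$. The Cartan involution is an algebra automorphism of $\vv$, and its composite with $x\mapsto x^*$ is a positive involution. Hence
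\[
\vv_+=\kk,\qquad\vv_-=\pp,\qquad b=\dim Y_V,\qquad e=0.
\]
Here $\kk$ is a subalgebra, and its unit group $\kk^\times$ is the complexification of $K_\infty$. This description is the same at the real and at the complex places of $K$.

Let $\FF\subset\omega_\infty$ be the Fock space, generated from $v_0$ by the operators $\nabla_w$ and $\overline\nabla_w$. Let $\FF^0$ be the subspace generated by the $\nabla_w$ with $w\in\kk$. We identify $\FF^0$ with the polynomial functions of $y\in\kk$, letting $\nabla_w$ act as multiplication by $\mathbf t(wy)$. By (\ref{eq:det}), the cochain $\kappa_\lambda$ takes values in $\FF^0$.

For $y\in\kk^\times$, let $j(y)$ be the determinant of right multiplication by $y$ on $\pp$. Let $r_i$ be the natural representation of $\kk^\times$ on $\bigwedge^i\pp\otimes S_\lambda(V)$.

\begin{lemma}\label{lem:graph}
There is a non-zero constant $C$ with the following property. Let $\alpha$ be a linear form on $\bigwedge^i\pp\otimes S_\lambda(V)$, placed on the first factor of $\pp\oplus\pp'$, and let $y\in\kk^\times$. Then the component of $\alpha\wedge\kappa_\lambda(y)$ of top degree on the first factor is
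\[
\pm\,C\,j(y)\,\vol\wedge\bigl(\alpha\circ r_i(y)\bigr).
\]
Here $\vol$ is a fixed volume form on the first factor, $\alpha\circ r_i(y)$ is placed on the second factor, and the sign depends only on $i$.
\end{lemma}

\begin{proof}
A pair $(X,X')\in\pp\oplus\pp'$ sends $x\in\vv_-$ to $X'x-xX$. We have
\[
\mathbf t\bigl((X'x-xX)y\bigr)=\mathbf t\bigl(x(\Ad(y)X'-X)y\bigr).
\]
The trace pairing is non-degenerate on $\pp$. So (\ref{eq:det}) shows that $c_b(y)$ is a non-zero constant times
\[
j(y)\vol\bigl(\Ad(y)X'-X\bigr).
\]
In a product with this form, we may replace $X$ by $\Ad(y)X'$ in the other factor. This proves the lemma for $\lambda=0$.

In general, passing from $c_b$ to $\kappa_k$ multiplies the form by the polynomial $z\mapsto\mathbf t(zy)^k/k!$. By Schur--Weyl duality, the $\lambda$-component of this polynomial is a positive multiple of $\tr(S_\lambda(z)S_\lambda(y))$. It therefore acts on the coefficients as a positive multiple of $S_\lambda(y)$.
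\end{proof}

Let $\mu$ be an irreducible constituent of some $r_i$. For $u\in\mu^*$ and $w\in\mu$, put
\[
m_{u,w}(y)=j(y)\langle u,\mu(y)w\rangle.
\]
These functions are components of the equivariant cochain $\kappa_\lambda$. So they belong to $\FF^0$, and they define an embedding of the $K_\infty\times K'_\infty$-module $\mu^*\boxtimes\mu$ in $\FF^0$.

\subsection{Transfer of cohomological representations}
We use two facts about an irreducible unitary representation $\pi_\infty$ with the infinitesimal character of $S_\lambda(V)$. First, all the differentials of its complex of cochains vanish (\cite{BW}, II.3.1), so
\[
H^i(\g,K_\infty;\pi_\infty\otimes M_\lambda)=\Hom_{K_\infty}(r_i,\pi_\infty).
\]
Second, suppose that this cohomology is non-zero. Then all these homomorphisms land in one $K_\infty$-type $\mu$, which has multiplicity one. Moreover, $\pi_\infty$ is the only irreducible unitary representation with this infinitesimal character which contains $\mu$ (\cite{VZ}, \S\S5--6).

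The theta lift of $\pi$ is spanned by the functions
\[
g'\longmapsto\int_{G(\Q)\backslash G(\A)}\theta(\omega(g,g')\phi)f(g)\,dg\qquad(\phi\in\omega,\ f\in\pi).
\]
Suppose that it is non-zero and cuspidal. By Howe duality (\cite{Howe}, \cite{GT}, \cite{Min}), it is an irreducible representation $\pi'$, and the integral factors as $t_\infty\otimes t_f$. Here $t_\infty:\FF\otimes\pi_\infty\to\pi'_\infty$ and $t_f:\omega_f\otimes\pi_f\to\pi'_f$ are surjective, invariant under $G$ and equivariant under $G'$.

\begin{proof}[Proof of Theorem 2]
We first compare infinitesimal characters. The Weyl algebra generated by the $\nabla_{e_j}$ and $D_j$ acts faithfully on $\Sym\vv$, with $\nabla_w$ acting as multiplication by $w$. In this representation, (\ref{eq:normalized}) is the natural action of $\g\oplus\g'$. By the Cauchy decomposition, $\Sym\vv$ is a sum of modules $S_\nu^*\boxtimes S_\nu$. Hence a central element of $U(\g')$ and its transpose in $U(\g)$ have the same image in the Weyl algebra. Therefore $\pi'_\infty$ and $\pi_\infty$ have the same infinitesimal character.

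Let $\mu$ be the $K_\infty$-type which carries the cohomology of $\pi_\infty$, and fix an embedding $\varepsilon:\mu\to\pi_\infty$. Choose dual bases $(w_l)$ of $\mu$ and $(u_l)$ of $\mu^*$, and define
\begin{equation}\label{eq:epsilon}
\varepsilon'(w)=\sum_lt_\infty\bigl(m_{u_l,w}\otimes\varepsilon(w_l)\bigr)\qquad(w\in\mu).
\end{equation}
This is a $K'_\infty$-homomorphism $\mu\to\pi'_\infty$. It is non-zero by Lemma \ref{lem:howe}. The facts recalled above give an isomorphism $\pi'_\infty\cong\pi_\infty$, which we normalize so that $\varepsilon'$ corresponds to $\varepsilon$.

Write a class $\alpha$ of degree $i$ as $\varepsilon\circ\beta$, with $\beta\in\Hom_{K_\infty}(r_i,\mu)$. The differential form attached to $\alpha\otimes x$ is rapidly decreasing. It differs from a compactly supported form by the differential of a rapidly decreasing one (\cite{Bor}). Since theta series have moderate growth, we may use this form itself in (\ref{eq:Theta}).

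We have $\beta\circ r_i(y)=\mu(y)\circ\beta$. Lemma \ref{lem:graph} and (\ref{eq:epsilon}) therefore show that the integral is
\[
\pm\,C'\,(\varepsilon'\circ\beta)\otimes t_f(\varphi\otimes x).
\]
The constant $C'\neq0$ is the product of $C$ and a ratio of measures. It does not depend on $i$, and it changes by a rational factor when the level changes. We absorb it into $t_f$.
\end{proof}

\begin{rem}
The restriction to partitions is a normalization of the twist. Let $\eta$ be an automorphic character of $U(1)$ over $F^+$ with the same weight at every $\tau\in\Phi$. Twisting $\pi$ by $\eta\circ N_{K'/F}\circ\det$ shifts all the entries of the highest weight by the same integer, so they can all be made non-negative.
\end{rem}

\section{Rational structures and motivic interpretation}

\subsection{Comparison of rational structures}
We now pass to the limit over levels. Cuspidal cohomology embeds in both $H^*_c$ and $H^*$ (\cite{Bor}). For a cuspidal representation $\pi$, write $H_\infty(\pi)=H^*(\g,K_\infty;\pi_\infty\otimes M_\lambda)$.

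Let $\pi_1,\dots,\pi_r$ be linearly independent irreducible spaces of cusp forms with the same finite part $\pi_f$. Suppose that $\bigoplus_lH(\pi_l)$ is defined over $\Qb$ in $H^*_c$. This holds, for example, if it is the whole $\pi_f$-isotypic part. Since $\pi_f$ is irreducible and admissible, the rational structure is the tensor product of a $\Qb$-form of $\pi_f$ and a graded $\Qb$-form of $\bigoplus_lH_\infty(\pi_l)$. The latter is well defined up to a single scalar. We call it the \emph{Betti form}.

\begin{coro}\label{cor:structures}
Suppose in addition that each $\pi_l$ satisfies the hypotheses of Theorem 2, and that the lifts $\pi'_l$ are linearly independent. Then $\bigoplus_lH(\pi'_l)$ is defined over $\Qb$ in $H^*(Y_W,M_\lambda)$. The two Betti forms correspond under a map which is a non-zero scalar on each $H_\infty(\pi_l)=H_\infty(\pi'_l)$. In particular, if $r=1$, they agree up to one scalar which is independent of the degree.
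\end{coro}

\begin{proof}
By Theorem 2, the space $\bigoplus_lH(\pi'_l)$ is spanned by the images of $\bigoplus_lH(\pi_l)$ under the maps $\Theta_\varphi$ with $\varphi\in\Sc_\lambda$. These maps are defined over $\Qb$ by Theorem 1, which proves the first assertion.

By Howe duality, the $\pi'_l$ have the same finite part, and the corresponding maps $t_f$ are non-zero multiples $a_lt$ of a single map $t$. Choose $\varphi\in\Sc_\lambda$ and an algebraic vector $x\in\pi_f$ with $t(\varphi\otimes x)\neq0$. Let $(\alpha_l)$ be a homogeneous element of the first Betti form. Then $(a_l\alpha_l)\otimes t(\varphi\otimes x)$ is an algebraic class. So the map $(a_l)$ sends the first Betti form into a fixed multiple of the second. The two have the same dimension, so it is onto.
\end{proof}

\begin{rem}
The conjecture of Prasanna and Venkatesh (\cite{PV}) explains the Betti forms in different degrees by an action of motivic cohomology on $H_\infty(\pi)$. For $r=1$, the corollary shows that an operator on $H_\infty(\pi)$ preserves the Betti form of $\pi$ if and only if it preserves that of $\pi'$. Over $\Qb$, this is the compatibility with theta lifting which the conjecture requires. It is obtained here without assuming that any motive exists.
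\end{rem}

\subsection{Central values}
We finally return to $L$-values. Keep the hypotheses of Theorem 2, and assume that $\pi$ is tempered. Let $n=\dim V$, and let $\varepsilon_{K'/K}$ be the quadratic character of $K'/K$.

We use the Rallis inner product formula (\cite{GQT}, \cite{Yam}). For factorizable data which are unramified outside a finite set $S$ of places, it states that the Petersson norm of the lift is
\begin{equation}\label{eq:rallis}
c_0\,\frac{L^S(1/2,\pi\times\chi)}{\prod_{j=1}^nL^S(j,\varepsilon_{K'/K}^j)}\prod_{v\in S}\int_{G_v}\langle\omega(g)\phi_v,\phi_v\rangle\langle\pi(g)f_v,f_v\rangle\,dg.
\end{equation}
Here $c_0\neq0$ depends only on the measures, and $\chi$ is the Hecke character of $K'$ which determines the splitting of $\omega$ over $G$.

\begin{coro}\label{cor:values}
There is a constant $Z\in\C^\times$, depending only on $V$, $W$, $\Phi$, $\delta$, $\lambda$ and $\pi_\infty$, such that
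\[
Z\cdot L^S(1/2,\pi\times\chi)\in\Qb
\]
for every normalized Weil representation and every $\pi$ as above for which $H(\pi)$ is defined over $\Qb$.
\end{coro}

\begin{proof}
Since $\pi_\infty$ is unitary, the complex conjugate of $M_\lambda$ is isomorphic to its dual. Fix such an isomorphism over $\Qb$ for each of the two groups. Choose $\varphi\in\Sc_\lambda$ and an algebraic vector $x\in\pi_f$, both factorizable, with $t_f(\varphi\otimes x)\neq0$.

By Poincar\'e duality for $H_\infty(\pi)$, there are algebraic classes $A=\alpha\otimes x$ and $A'=\alpha'\otimes x$ of complementary degrees with $\int_{Y_V}A\wedge\overline{A'}\neq0$. This integral is algebraic. By Theorem 1, so is
\[
\int_{Y_W}\Theta_\varphi A\wedge\overline{\Theta_\varphi A'},
\]
because it is the pairing of two algebraic interior classes.

By Theorem 2 and (\ref{eq:rallis}), the ratio of the two integrals is a product of three terms, up to an algebraic factor. The first is $L^S(1/2,\pi\times\chi)$. The second is a non-zero constant which depends only on the data listed in the statement; it includes $|\Omega_\lambda|^{-2}$ and the archimedean integrals. The third is the product of the integrals at the finite places of $S$, formed with $\Omega_\lambda\varphi$ and divided by the norm of $x$.

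These last integrals are non-zero because the lift is non-zero. Their integrands take algebraic values. By the Cartan decomposition and the asymptotics of matrix coefficients, each is the value of a rational function with algebraic coefficients at an algebraic point. So the third term belongs to $\Qb^\times$, and the corollary follows.
\end{proof}

\begin{rem}
As in Theorem 1 of \cite{GL}, the archimedean factor is left unevaluated. The argument differs from that of \cite{H97} and \cite{GL} in that it does not use holomorphic forms, and so it allows $K$ to have complex places.
\end{rem}

\appendix

\section{Types of minimal degree}

\subsection{A non-vanishing lemma}
We keep the notation of Subsection \ref{ss:kernel}. The Fock space $\FF$ is a polynomial ring in the operators $\nabla_w$ with $w\in\vv_+$ and $\overline\nabla_w$ with $w\in\vv_-$. It is therefore bigraded, say by $(d_+,d_-)$, and $\FF^0$ is the part with $d_-=0$. We use the following result of Howe (\cite{Howe}, \S3): every $K_\infty$-isotypic component of $\FF$ is generated under $U(\g')$ by its subspace of lowest total degree.

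\begin{lemma}\label{lem:howe}
Let $\pi_\infty$ be an irreducible $(\g,K_\infty)$-module, and let $\pi'_\infty$ be a $(\g',K'_\infty)$-module. Let $t_\infty:\FF\otimes\pi_\infty\to\pi'_\infty$ be a non-zero map which is $(\g,K_\infty)$-invariant and $(\g',K'_\infty)$-equivariant. Let $\mu$ be a constituent of some $r_i$, and let $\varepsilon:\mu\to\pi_\infty$ be a non-zero $K_\infty$-homomorphism. Then the map $\varepsilon'$ of (\ref{eq:epsilon}) is non-zero.
\end{lemma}

\begin{proof}
Let $\FF_\mu$ be the $\mu^*$-isotypic component of $\FF$. The complex numbers of absolute value one form a central subgroup of $K_\infty$. Its character on the part of bidegree $(d_+,d_-)$ determines $d_+-d_-$, so this difference is constant on $\FF_\mu$. The functions $m_{u,w}$ show that $\FF_\mu\cap\FF^0\neq0$. Hence this intersection is the subspace of lowest degree of $\FF_\mu$.

Up to a character, $\FF^0$ is a $K_\infty\times K'_\infty$-submodule of the ring of regular functions on $\kk^\times$. By the Peter--Weyl theorem, $\FF_\mu\cap\FF^0$ is irreducible. It is therefore spanned by the $m_{u,w}$.

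By Schur's lemma,
\[
t_\infty\bigl(m_{u,w}\otimes\varepsilon(w_1)\bigr)=\frac{\langle u,w_1\rangle}{\dim\mu}\,\varepsilon'(w).
\]
Suppose that $\varepsilon'=0$. Then $t_\infty$ vanishes on $(\FF_\mu\cap\FF^0)\otimes\varepsilon(\mu)$. By Howe's result and $\g'$-equivariance, it vanishes on $\FF_\mu\otimes\varepsilon(\mu)$. By $K_\infty$-invariance, it vanishes on $\FF\otimes\varepsilon(\mu)$. The vectors $v\in\pi_\infty$ with $t_\infty(\FF\otimes v)=0$ thus form a non-zero submodule. Since $\pi_\infty$ is irreducible, we get $t_\infty=0$, a contradiction.
\end{proof}

\end{document}
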